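\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\f}{\mathfrak f}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Maximal hypoellipticity for polynomials in pseudodifferential operators and a conjecture of Nourrigat}
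\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Let $X_1,\dots,X_m$ be first order pseudodifferential operators with purely imaginary principal symbols, satisfying the bracket condition. We show that a polynomial in the $X_j$ satisfies maximal estimates at a point of the cosphere bundle if and only if its principal part is injective in the nontrivial representations of the Helffer--Nourrigat cone at that point. This was conjectured by Nourrigat in 1986. The case of vector fields is due to Androulidakis, Mohsen and Yuncken and, microlocally, to Mohsen. We allow weights and matrix coefficients, and we find the optimal constants. We also replace the bracket condition by a finite type condition which every real analytic system satisfies. For smooth systems, an example shows that this condition cannot be omitted.
\end{abstract}

\tableofcontents

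\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}
A polynomial $P$ of degree $k$ in vector fields $X_1,\dots,X_m$ is maximally hypoelliptic when, locally in $L^2$, $Pu$ and $u$ control all monomials of degree at most $k$ applied to $u$. Helffer and Nourrigat conjectured that this property is detected by representations of a nilpotent group, and proved many cases \cite{HN85}. Their conjecture is now a theorem; see \cite{Deb} for a survey.

\begin{thm}[\cite{AMY}]\label{thm:AMY}
Let $X_1,\dots,X_m$ be real vector fields satisfying H\"ormander's bracket condition. A polynomial in the $X_j$ with smooth coefficients is maximally hypoelliptic if and only if its principal part is injective on the smooth vectors of every nontrivial representation in the Helffer--Nourrigat cone.
\end{thm}

Mohsen \cite{MohMicro} recently proved the microlocal version, in which the coefficients are pseudodifferential and the $X_j$ remain vector fields. The bracket condition, however, makes sense for arbitrary first order pseudodifferential operators $X_j$ whose principal symbols $ip_j$ are purely imaginary. It holds at $z\in S^*M$ if some iterated Poisson bracket of the $p_j$ is nonzero at $z$. In this generality one has the following subelliptic estimate.

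\begin{thm}[\cite{BCN}]
If $M$ is closed and the brackets of length at most $N$ have no common zero, then $\|u\|_{H^{1/N}}\le C(\sum_j\|X_ju\|+\|u\|)$.
\end{thm}

In 1986, Nourrigat \cite{Nou86} conjectured that the criterion for maximal estimates extends to such systems, and proved its necessity; see also \cite{Nou87}. He later obtained sufficiency for first order systems extending those of Egorov's subelliptic theorem \cite{Nou90}. To our knowledge the general case has remained open. The groupoids used in \cite{AMY,MohMicro} are built from the flows of the $X_j$ on $M$, which are not available here.

We prove this conjecture. We first state the result without weights. For a word $I=(i_1,\dots,i_l)$, write $X^I=X_{i_1}\cdots X_{i_l}$ and $|I|=l$. Let $\Psi^r$ denote the properly supported classical pseudodifferential operators of order $r$.

\begin{thmx}\label{thm:A}
Let $M$ be a manifold, and let $X_1,\dots,X_m\in\Psi^1$ have purely imaginary principal symbols satisfying the bracket condition at $z_0\in S^*M$. Let $P=\sum_{|I|\le k}A_IX^I$ with $A_I\in\Psi^0$ and $k\ge1$. The following are equivalent.
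\begin{enumerate}
\item For every $\ell\in\Gamma_{z_0}\setminus\{0\}$, the operator $\sigma(P,z_0,\pi_\ell)$ is injective on smooth vectors.
\item There are a neighbourhood $V$ of the base point of $z_0$, an operator $B\in\Psi^0$ elliptic at $z_0$ and $C>0$ such that
\[
\sum_{|I|\le k}\|BX^Iu\|\le C(\|Pu\|+\|u\|),\qquad u\in C_c^\infty(V).
\]
\end{enumerate}
\end{thmx}

\paragraph{The cone and the symbol.}
Let $\f$ be the free real Lie algebra on $\tilde X_1,\dots,\tilde X_m$, graded by length, with dilations $\alpha_t$. Sending $\tilde X_j$ to $X_j$ and to $p_j$ gives Lie algebra homomorphisms $Y\mapsto X_Y$ and $Y\mapsto p_Y$, and $X_Y$ has principal symbol $ip_Y$. Choose $N$ so that $p_Y(z_0)\neq0$ for some $Y\in\f^{\le N}$. Let $\g=\f/\f^{>N}$, identified with $\f^{\le N}$ as a vector space, and let $G$ be its simply connected group. Define
\[
J_t:T^*M\setminus0\to\g^*,\qquad J_t(x,\xi)(Y)=p_{\alpha_tY}(x,\xi).
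\]
The \textbf{Helffer--Nourrigat cone} $\Gamma_z$ is the set of limits of $J_{t_n}(x_n,\xi_n)$, where $t_n\to0^+$ and $[x_n,\xi_n]\to z$ in $S^*M$. Let $\pi_\ell$ be the irreducible representation which the orbit method attaches to $\ell\in\g^*$. With $\sigma_0$ the classical principal symbol, put
\[
\sigma(P,z,\pi)=\sum_{|I|=k}\sigma_0(A_I)(z)\otimes d\pi(\tilde X^I).
\]

\paragraph{Main theorem.}
From now on $M$ is closed. Give $X_j$ and $\tilde X_j$ a weight $\nu_j\in\{1,2,\dots\}$, put $|I|=\nu_{i_1}+\dots+\nu_{i_l}$, and grade $\f$ accordingly. An \emph{operator of order $k$} is an operator $P=\sum_{|I|\le k}A_IX^I$, where the $A_I$ are possibly rectangular matrices over $\Psi^0$.

\begin{definition}
The system is \emph{of finite type} if, for some $N\ge\max\nu_j$, every $p_Y$ with $Y\in\f$ is a linear combination of the $p_Z$, $Z\in\f^{\le N}$, with coefficients in $C^\infty(S^*M)$.
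\end{definition}

We use this $N$ to define $\g$, $\Gamma_z$ and $\sigma$ as above. The bracket condition on $S^*M$ implies finite type, and \emph{so does real analyticity of the $p_j$} (Proposition~\ref{prop:finite}). A system of finite type has a scale of Sobolev spaces $W^s$, $s\in\R$, with norms $\|\cdot\|_s$. If $k$ is a common multiple of the weights, then
\begin{equation}\label{eq:Wk}
W^k=\{u\in L^2(M):X^Iu\in L^2(M)\text{ for }|I|\le k\},
\end{equation}
and the other spaces are obtained by interpolation and duality. Under the bracket condition, $W^\infty=\bigcap W^s$ is $C^\infty(M)$ and $W^{-\infty}=\bigcup W^s$ is the space of all distributions. We say that $u\in W^s$ \emph{at} $z$ if $Bu\in W^s$ for some scalar $B\in\Psi^0$ elliptic at $z$.

\begin{thmx}\label{thm:B}
Let $X_1,\dots,X_m$ be a weighted system of finite type, $P$ an operator of order $k\ge1$, and $z_0\in S^*M$. The following are equivalent.
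\begin{enumerate}
\item For every $\ell\in\Gamma_{z_0}\setminus\{0\}$, the operator $\sigma(P,z_0,\pi_\ell)$ is injective on smooth vectors.
\item For every (equivalently, for one) $s\in\R$, there are a scalar $B\in\Psi^0$ elliptic at $z_0$ and $C>0$ such that $\|Bu\|_{s+k}\le C(\|Pu\|_s+\|u\|_{s+k-1})$ for all smooth $u$.
\item For all $z$ in some neighbourhood of $z_0$, all $s\in\R$ and all $u\in W^{-\infty}$, if $Pu\in W^s$ at $z$, then $u\in W^{s+k}$ at $z$.
\end{enumerate}
In particular the set of such points $z_0$ is open. It is all of $S^*M$ if and only if, for every (equivalently, for one) $s$, the conditions $u\in W^{-\infty}$ and $Pu\in W^s$ imply $u\in W^{s+k}$. Under the bracket condition, this is also equivalent to left invertibility of $P:W^{s+k}\to W^s$ modulo compact operators.
\end{thmx}

If the $X_j$ are bracket generating vector fields, then $\bigcup_{z\in S^*_xM}\Gamma_z$ is the cone of \cite{AMY} at $x$, and we recover Theorem~\ref{thm:AMY} with weights. The method also gives a lower bound of the type of Melin's inequality \cite{Mel}, which determines the best constants in the maximal estimates (Corollary~\ref{cor:const}).

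\begin{thmx}\label{thm:C}
Let $X_1,\dots,X_m$ be a weighted system of finite type, and let $P$ be an operator of order $k\ge1$ with square matrix coefficients. The following are equivalent.
\begin{enumerate}
\item $\Re\langle\sigma(P,z,\pi_\ell)v,v\rangle\ge0$ for all $z\in S^*M$, $\ell\in\Gamma_z\setminus\{0\}$ and smooth $v$.
\item For every $\eps>0$ there is $C_\eps$ such that $\Re\langle Pu,u\rangle\ge-\eps\|u\|_{k/2}^2-C_\eps\|u\|^2$ for all smooth $u$.
\end{enumerate}
\end{thmx}

\begin{ex}\label{ex:intro}
Near $z_0=(0;0,0,1)\in S^*\R^3$, take $p_1=\xi_1$ of weight $1$ and $p_2=(x_1^2+x_2^2)\xi_3+\xi_2^2/\xi_3$ of weight $2$. For $\lambda\in\C$, the operator
\[
P=(X_1^2+iX_2)^2+i\lambda[X_1,[X_1,X_2]]
\]
is maximally hypoelliptic at $z_0$ if and only if $\lambda\notin[\frac12,\infty)$. The computation is in Section~\ref{sec:examples}.
\end{ex}

One might hope to remove every hypothesis on the brackets. Theorem~\ref{thm:B} does this for real analytic systems. For smooth systems the resulting statement is false, already for two vector fields on the torus (Proposition~\ref{prop:counter}).

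\paragraph{Method and related work.}
We blow up the system at high frequency by an ultraproduct, and obtain unitary representations of $G$. The central step is to show that their supports fill exactly the cone. One inclusion comes from the Fefferman--Phong inequality. The other comes from superposing wave packets, in the manner of \cite{CF}, along Hamiltonian flows. An induction modelled on Kirillov's turns these two approximate localisations into an exact one. The use of boxes in phase space is in the spirit of \cite{Fef}, and the approximation of systems by representations goes back to \cite{RS,HN85,Nou86}.

We also need to pass from injectivity to a uniform estimate on a closed cone of representations. Results of this kind are due to Helffer and Nourrigat \cite{HN79} and Hebisch \cite{Heb}, and there is an abstract version by Mohsen \cite{MohAbs}. We prove the form we need, by an induction over quotients as in \cite{HN79}.

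For bracket generating vector fields, Theorem~\ref{thm:C} is close to the essential norm formula of \cite{AMY}. Elliptic operators along singular foliations, where the bracket condition fails, were studied in \cite{AS}. We work only in $L^2$. We do not construct a calculus of parametrices, nor do we treat the multi-parameter structures of \cite{MohMicro}. For the $L^p$ theory of vector fields, see \cite{Str}.

\paragraph{Structure of the paper.}
\begin{itemize}
\item Section~\ref{sec:systems} collects the elementary properties of systems of finite type.
\item Section~\ref{sec:sobolev} constructs the Sobolev spaces and the limit representations.
\item Section~\ref{sec:groups} contains the results on nilpotent groups.
\item Section~\ref{sec:cone} identifies the limits with the cone.
\item Section~\ref{sec:proofs} proves Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C}, and treats the examples.
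\item Appendix~\ref{app} constructs the test functions used in Section~\ref{sec:cone}. It depends only on Section~\ref{sec:systems}.
\end{itemize}

\paragraph{Conventions.}
\begin{enumerate}
\item We use $H_p=\partial_\xi p\cdot\partial_x-\partial_xp\cdot\partial_\xi$ and $\{p,q\}=H_pq$. The Weyl quantisation of $a$ is $a^w$.
\item Representations are unitary and strongly continuous, and $d\pi(Y)$ is the generator of $\pi(\exp sY)$.
\item Scalar operators act diagonally on vector valued functions. The notation $T\ge\mu$ means $\Re\langle Tv,v\rangle\ge\mu\|v\|^2$.
\end{enumerate}

\section{Systems of finite type}\label{sec:systems}
Here we record the commutation relations on which everything rests, and the invariance properties of the cone.

\subsection{Commutation relations}
\begin{prop}\label{prop:finite}
The system is of finite type if the bracket condition holds at every point of $S^*M$. It is also of finite type if $M$ is real analytic and the $p_j$ are real analytic on $T^*M\setminus0$.
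\end{prop}
\begin{proof}
In the first case, finitely many brackets $q_a$ have no common zero, and $p=\sum_a(pq_a/\sum_bq_b^2)q_a$ for any $p$. In the second case, the real analytic functions on a closed cube form a Noetherian ring \cite{Fri}. So the ideals generated by $\{p_Z:Z\in\f^{\le N}\}$ stabilise on a neighbourhood of each point of $S^*M$. We conclude by compactness and a smooth partition of unity.
\end{proof}

Fix a system of finite type and a smooth positive density on $M$. Since $[X_Y,\Psi^0]\subset\Psi^0$, moving a coefficient past an $X_j$ lowers the order. Thus orders add under products and are preserved by adjoints, and $\sigma$ respects both operations. Changing $X_j$ by an element of $\Psi^0$ affects neither orders nor symbols, so we assume that the $X_j$ are skew-symmetric. If $P$ has order $k\ge1$ and $B\in\Psi^0$ is scalar, then $[P,B]$ has order $k-1$, because $\Psi^{-1}X_j\subset\Psi^0$.

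Fix a homogeneous basis $e_1,\dots,e_D$ of $\g$, with weights $w_1\ge\dots\ge w_D$. Write
\[
X_Y^t=X_{\alpha_tY},\qquad p_Y^t=p_{\alpha_tY},\qquad E_a^t=X^t_{e_a}.
\]
The finite type condition gives, for $Y,Z\in\g$ and with the bracket of $\g$ on the right,
\begin{align}
\{p_Y^t,p_Z^t\}&=p^t_{[Y,Z]}+t\sum_af_a(t)\,p^t_{e_a},\label{eq:poisson}\\
[X_Y^t,X_Z^t]&=X^t_{[Y,Z]}+t\sum_aA_a(t)E_a^t+tA_0(t).\label{eq:comm}
\end{align}
Here the $f_a(t)$ and $A_a(t)$ are polynomials in $t$, with coefficients in $C^\infty(S^*M)$ and $\Psi^0$ respectively. Indeed, for homogeneous $Y,Z$ of total weight at most $N$ there is no error term. Otherwise $[Y,Z]=0$ in $\g$, and the bracket in $\f$ is expressed through brackets of strictly smaller weight.

\subsection{The cone}
For $K\subset S^*M$, put $\Gamma_K=\bigcup_{z\in K}\Gamma_z$.
\begin{prop}\label{prop:cone}
The set $\{(z,\ell):\ell\in\Gamma_z\}$ is closed. Each $\Gamma_z$ contains $0$, and is invariant under dilations and under the coadjoint action.
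\end{prop}
\begin{proof}
Only the last claim needs an argument. Let $J_{t_n}(x_n,\xi_n)\to\ell$, and move $(x_n,\xi_n)$ for time $s$ along the Hamiltonian flow of $p_Y^{t_n}$. Its image in $S^*M$ moves by $O(t_n)$. By \eqref{eq:poisson} and Gronwall's lemma, its image under $J_{t_n}$ converges to $\ell\circ e^{s\ad Y}$.
\end{proof}
In particular, if $K$ is compact, then $\Gamma_K$ is closed and equals the intersection of the $\Gamma_{K'}$ over the compact neighbourhoods $K'$ of $K$.

\section{Sobolev spaces and limit representations}\label{sec:sobolev}
We treat two settings together.
\begin{itemize}
\item[(P)] The pseudodifferential system, with $\cH=L^2(M)$, $\cD=C^\infty(M)$ and $0<t\le1$.
\item[(R)] A representation $\rho$ of $G$ on $\cH$, with $\cD=C^\infty(\rho)$, $X_Y=d\rho(Y)$ and any $t>0$. Here $\Psi^0$ is replaced by $\C$, operators of order $k$ are taken homogeneous of degree $k$, and \eqref{eq:comm} has no error term.
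\end{itemize}
Constants never depend on $t$ or $\rho$. Section~\ref{sec:ref} constructs a reference operator $\Lambda$. Section~\ref{sec:dyadic} studies its dyadic decomposition, and Section~\ref{sec:limits} defines the limits.

\subsection{The reference operator}\label{sec:ref}
Let $L$ be a common multiple of the $w_a$, and put
\[
\Delta_t=-\sum_a(E_a^t)^2,\qquad R_t=\sum_a\big(-(E_a^t)^2\big)^{L/w_a}=t^{2L}R_1.
\]
Let $|u|_{l,t}^2=\sum_Q\|Qu\|^2$, where $Q$ runs over the words of \emph{length} at most $l$ in the $E_a^t$.

\begin{lemma}\label{lem:energy}
Let $S_t$ be $\Delta_t$ or $R_t$. Then $|u|_{l,t}\le C_l\|(1+S_t)^lu\|$ for all $u\in\cD$.
\end{lemma}
\begin{proof}
Write $S_t=\sum_a(-(E_a^t)^2)^{n_a}$. For a skew-symmetric $E$, the sequence $\|E^iv\|$ is log-convex, so
\begin{equation}\label{eq:interp}
\|E^iv\|\le\eps\|E^nv\|+C_\eps\|v\|,\qquad i<n.
\end{equation}
Let $E=E_a^t$ and $n=n_a$, and let $Q$ be a word of length at most $l$. We have $QE^{2n}=E^{2n}Q+\sum_{j<2n}E^jQ_j$, where $Q_j$ is a multiple of $(\ad E)^{2n-j}Q$. By \eqref{eq:comm}, $Q_j$ is a combination of words of length at most $l$, with coefficients bounded in $\Psi^0$. Therefore $(-1)^n\langle QE^{2n}u,Qu\rangle$ is $\|E^nQu\|^2$ plus terms $\pm\langle E^iQ_ju,E^{i'}Qu\rangle$ with $i<n$ and $i'\le n$.

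Put $\Sigma^2=\sum_{a,Q}\|(E_a^t)^{n_a}Qu\|^2$. Commute the coefficients of $Q_j$ to the left, apply \eqref{eq:interp}, and sum over $a$ and $Q$. This gives
\[
\Sigma^2\le|S_tu|_{l,t}|u|_{l,t}+(\eps\Sigma+C_\eps|u|_{l,t})(\Sigma+|u|_{l,t}).
\]
Since every $n_a\ge1$, it follows that
\[
|u|_{l+1,t}\le C(\Sigma+|u|_{l,t})\le C(|S_tu|_{l,t}+|u|_{l,t}).
\]
The lemma follows by induction on $l$.
\end{proof}

\begin{lemma}\label{lem:esa}
The operator $R_t$ is essentially self-adjoint, and $\cD$ is a core for every power of its closure. In setting \textup{(P)}, the same holds for $\Delta_t$.
\end{lemma}
\begin{proof}
In setting (R), each $R_t^n$ comes from a formally self-adjoint Rockland operator on $G$. Such an operator is essentially self-adjoint on the smooth vectors of every representation \cite[Proposition~4.1.15]{FR}.

In setting (P), fix $n$ and an integer $r$ larger than the classical order of $S_t^n$. Let $\Theta\in\Psi^1$ be positive, elliptic and invertible, and use $\|\Theta^{-r}u\|$ as the norm of $H^{-r}$. We have $\Theta^{-r}E_a^t\Theta^r-E_a^t\in\Psi^0$. Expanding and using \eqref{eq:interp} as above gives $\Theta^{-r}S_t\Theta^r\ge1-c$ for some $c\ge1$. Hence
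\[
\|u\|_{H^{-r}}\le\|(c+S_t)^nu\|_{H^{-r}},
\]
and this extends by continuity to $u\in L^2$. So no nonzero $u\in L^2$ is orthogonal to $(c+S_t)^n\cD$, which proves the claim.
\end{proof}

We keep the same names for the closures. By the two lemmas, the space $W^\infty=\bigcap_n\operatorname{dom}R_1^n$ is the completion of $\cD$ for the norms $|\cdot|_{l,1}$. In (P) it also equals $\bigcap_n\operatorname{dom}\Delta_t^n$, and in (R) it equals $\cD$. All our identities and estimates extend to $W^\infty$. Define
\[
\Lambda=(1+R_1)^{1/2L}\ \text{ in (P)},\qquad \Lambda=\Lambda_\rho=R_1^{1/2L}\ \text{ in (R)}.
\]
When $\Lambda\ge1$, let $W^s$ be the completion of $W^\infty$ for $\|u\|_s=\|\Lambda^su\|$. In (P), $\cD$ is dense in each $W^s$, so these are spaces of distributions.

In (R), $\ker\Lambda$ is the space of invariant vectors. We write $\cH'=(\ker\Lambda)^\perp$, which is the closed span of the ranges of the $d\rho(e_a)$.

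\subsection{Dyadic decomposition}\label{sec:dyadic}
Let $\Pi_j$ be the spectral projection of $\Lambda$ for $[2^j,2^{j+1})$, and put $\Pi_{j,h}=\Pi_j+\dots+\Pi_{j+h-1}$.

\begin{lemma}\label{lem:decay}
If $P$ has order $k\ge0$, then for every $K$,
\begin{equation}\label{eq:decay}
\|\Pi_iP\Pi_j\|\le C_K2^{kj-K|i-j|}.
\end{equation}
\end{lemma}
\begin{proof}
Lemma~\ref{lem:energy} with $t=2^{-j}$ gives $|\Pi_ju|_{l,t}\le C_l\|u\|$, and hence $\|P\Pi_j\|\le C2^{kj}$. Applying this to $\Lambda^{2Ln}P$, which has order $k+2Ln$, proves \eqref{eq:decay} for $i\ge j$. For $i<j$, use $P^*$.
\end{proof}

By Schur's test, $\Lambda^sP\Lambda^{-s-k}$ is bounded on $\cH'$ for every real $s$. In particular $P:W^{s+k}\to W^s$ is bounded.

An \emph{expression} is a matrix $T$ whose entries are finite sums of products of operators $\Lambda^sP\Lambda^{-s-k}$, each $P$ being given with a presentation. Expressions satisfy \eqref{eq:decay} with $k=0$, and are stable under products and adjoints. In (R) we write $T(\rho)$ to indicate the representation. Note that
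\begin{equation}\label{eq:dil}
T(\rho\circ\alpha_t)=T(\rho),\qquad\Lambda_{\rho\circ\alpha_t}=t\Lambda_\rho.
\end{equation}
If $T$ is an expression in (P), replacing $\Lambda$ by $\Lambda_\rho$ and each $P$ by $\sigma(P,z,\rho)$ gives an expression $T(z,\rho)$ in (R). It is norm continuous in $z$, uniformly in $\rho$.

The next lemma is a form of the IMS localisation formula.
\begin{lemma}\label{lem:IMS}
Let $T$ be an expression with $T\ge\mu$ on the range of $\Pi_{j,h}$ for all $j\ge j_0$, where $j_0=-\infty$ is allowed. Then $T\ge\mu-C/h$ on the spectral subspace $\{\Lambda\ge2^{j_0+h}\}$ of $\cH'$, with $C$ depending only on $T$.
\end{lemma}
\begin{proof}
We have $h^{-1}\sum_j\Pi_{j,h}=1$ on $\cH'$, and
\[
T-\frac1h\sum_j\Pi_{j,h}T\Pi_{j,h}=\sum_{i,j}\min\Big(1,\frac{|i-j|}h\Big)\Pi_iT\Pi_j.
\]
The right side has norm at most $C/h$, by \eqref{eq:decay} and Schur's test.
\end{proof}

\begin{lemma}\label{lem:reg}
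Suppose that $\Lambda\ge1$, that an operator $P$ satisfies \eqref{eq:decay}, and that for every $s$,
\[
\|u\|_{s+k}\le C_s(\|Pu\|_s+\|u\|_{s+k-1}),\qquad u\in W^\infty.
\]
If $u\in W^{-\infty}$ and $Pu\in W^{s_0}$, then $u\in W^{s_0+k}$.
\end{lemma}
\begin{proof}
Let $s=\sup\{s'\le s_0:u\in W^{s'+k}\}$, $T=\Lambda^sP\Lambda^{-s-k}$ and $v=\Lambda^{s+k}u$. For $0<\eps\le\frac12$ and $r\ge1$, put
\[
\eps'=\min(\eps,s_0-s),\qquad m_r=\sum_j\min(2^{\eps'j},r2^{-\eps j})\Pi_j.
\]
Then $m_rv\in\cH$. Also $\|m_rTm_r^{-1}-T\|\le C\eps$ uniformly in $r$, by \eqref{eq:decay} and Schur's test. The hypothesis gives
\[
\|m_rv\|\le C_s\big(\|m_rTv\|+C\eps\|m_rv\|+\|\Lambda^{-1}m_rv\|\big).
\]
Take $\eps$ with $C_sC\eps\le\frac12$. Since $Tv\in W^{\eps'}$ and $v\in W^{\eps'-1}$, the norm $\|m_rv\|$ stays bounded as $r\to\infty$. Thus $u\in W^{s+k+\eps'}$. This forces $\eps'=0$, that is, $s=s_0$.
\end{proof}

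\subsection{Limits}\label{sec:limits}
Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. In (P), take a sequence $t_n\to0^+$. In (R), take a sequence of representations $\rho_n$, and put $t_n=1$.

The \emph{ultraproduct} is the Hilbert space of bounded sequences $(u_n)$ modulo those with $\lim_\omega\|u_n\|=0$. Bounded sequences of operators act on it. Let $\cD_\omega$ consist of the classes $[u_n]$ of sequences in $W^\infty$ with $\sup_n|u_n|_{l,t_n}<\infty$ for every $l$, and let $\cH_\omega$ be its closure. A bounded sequence is \emph{band-limited} if the spectral supports of the $u_n$ for $t_n\Lambda$ lie in a fixed compact subset of $(0,\infty)$.

\begin{prop}\label{prop:limit}
There is a representation $\rho$ of $G$ on $\cH_\omega$, called the \emph{limit}, with the following properties.
\begin{enumerate}
\item $\cD_\omega$ is dense in the Fr\'echet space $C^\infty(\rho)$, and $d\rho(Y)[u_n]=[X_Y^{t_n}u_n]$ on $\cD_\omega$.
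\item For $\phi\in C_0([0,\infty))$ and $[u_n]\in\cH_\omega$, we have $\phi(\Lambda_\rho)[u_n]=[\phi(t_n\Lambda)u_n]$. The classes of band-limited sequences lie in $\cD_\omega$ and are dense in $\cH'_\omega$.
\item A bounded sequence of operators $K_n$ with $\|K_nE_a^{t_n}\|\to0$ for all $a$ annihilates $\cH_\omega'$.
\item In \textup{(P)}, $\Psi^0$ acts on $\cH_\omega$ and commutes with $\rho$. On $\cH'_\omega$, this action factors through $\sigma_0$ and extends to a representation of $C(S^*M)$.
\item An expression $T$ preserves $\cH'_\omega$. Its restriction $T_\omega$ is obtained by replacing $\Lambda$ by $\Lambda_\rho$, and each $P$ of order $k$ by $\sum_{|I|=k}A_I\,d\rho(\tilde X^I)$. In \textup{(R)}, this says that $T_\omega=T(\rho)$.
\end{enumerate}
\end{prop}
\begin{proof}
The formula in (a) is well defined on $\cD_\omega$, because $\|Xu\|^2\le\|u\|\|X^2u\|$ for skew-symmetric $X$. By \eqref{eq:comm}, it gives a representation of $\g$ by skew-symmetric operators.

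In (R), this representation integrates to $\rho(g)[u_n]=[\rho_n(g)u_n]$. In (P), Lemma~\ref{lem:energy} shows that $(1+\Delta_{t_n})^{-1}$ preserves $\cD_\omega$. So $1-\sum_ad\rho(e_a)^2$ maps $\cD_\omega$ onto itself, and is essentially self-adjoint. By Nelson's theorem \cite[Theorem~5]{Nel}, the representation of $\g$ then integrates to a representation $\rho$ of $G$.

In both settings, $(1+R_{t_n})^{-1}$ preserves $\cD_\omega$, and is inverse there to $1+\Lambda_\rho^{2L}$. The formula in (b) follows by the Stone--Weierstrass theorem. If $\phi$ has compact support, then $\phi(\Lambda_\rho)\cH_\omega\subset\cD_\omega$ by Lemma~\ref{lem:energy}. This gives the remaining claims of (a) and (b).

Claim (c) holds because the spaces $d\rho(e_a)\cD_\omega$ span a dense subspace of $\cH_\omega'$. In (d), commutation follows from $\|[X_Y^t,A]\|=O(t)$, and $\Psi^{-1}$ annihilates $\cH_\omega'$ by (c). We thus get a unital $*$-representation of $C^\infty(S^*M)$, which is automatically continuous for the supremum norm.

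For (e), estimate \eqref{eq:decay} shows that $T$ sends band-limited sequences into $\cH'_\omega$. It therefore suffices to consider $T=\Lambda^sP\Lambda^{-s-k}$. For band-limited sequences,
\[
\langle Tu_n,u_n'\rangle=\big\langle t_n^kP(t_n\Lambda)^{-s-k}u_n,\ (t_n\Lambda)^su_n'\big\rangle.
\]
We pass to the limit using (a) and (b). The terms of $P$ with $|I|<k$ disappear.
\end{proof}

In (P), for a Borel set $K\subset S^*M$, we write $\cH_K\subset\cH'_\omega$ for the corresponding spectral subspace of $C(S^*M)$. It is invariant under $\rho$ and under every $T_\omega$.

\section{Representations of nilpotent groups}\label{sec:groups}
This section concerns setting (R) only. Section~\ref{sec:supp} recalls the notion of support. Section~\ref{sec:sep} shows how Euclidean norms on $\g$ detect it, and Section~\ref{sec:unif} passes from injectivity to uniform estimates.

\subsection{Supports}\label{sec:supp}
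We use the orbit method as presented in \cite{CG}. The representation $\pi_\ell$ is induced from the character $e^{i\ell}$ of a subgroup $H=\exp\mathfrak h$, and $\ell+\mathfrak h^\perp$ is contained in the coadjoint orbit of $\ell$. The resulting bijection $\g^*/G\to\widehat G$ is a homeomorphism \cite{Bro}.

Thus a representation $\rho$ has a \emph{support} $\supp\rho\subset\g^*$, consisting of those $\ell$ for which $\pi_\ell$ is weakly contained in $\rho$. It is closed and coadjoint invariant, and $\rho$ is weakly contained in $\bigoplus_{\ell\in\supp\rho}\pi_\ell$ \cite[\S18.1]{Dix}.

If $\rho$ is the limit of $(\rho_n)$, then $\|\rho(f)\|\le\lim_\omega\|\rho_n(f)\|$ for $f\in C_c(G)$. Hence $\supp\rho$ lies in every closed invariant set which contains $\supp\rho_n$ for all large $n$.

\begin{lemma}\label{lem:weak}
Let $\rho$ be weakly contained in $\rho_0$. If $T$ is an expression and $T(\rho_0)\ge\mu$, then $T(\rho)\ge\mu$. The same holds for an element of the enveloping algebra, acting on smooth vectors.
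\end{lemma}
\begin{proof}
We may assume that $\rho$ has a cyclic vector $v$, and replace $\rho_0$ by an infinite multiple. There are then vectors $v_n$ with $\langle\rho_0(g)v_n,v_n\rangle\to\langle\rho(g)v,v\rangle$ locally uniformly \cite[\S18.1]{Dix}. The map $\rho(f)v\mapsto[\rho_0(f)v_n]$, for $f\in C_c^\infty(G)$, embeds $\rho$ in the limit of the constant sequence $\rho_0$. The inequalities hold in that limit by Proposition~\ref{prop:limit}.
\end{proof}

\subsection{Detecting the support}\label{sec:sep}
Given a Euclidean norm on $\g$, we denote an orthonormal basis by $Y_1,\dots,Y_D$. Distances in $\g^*$ are measured in the dual norm.

\begin{lemma}\label{lem:dist}
For any Euclidean norm, any $\ell\in\g^*$ and any $C^1$ vector $v$ of a representation $\rho$,
\[
\sum_a\|(d\rho(Y_a)-i\ell(Y_a))v\|^2\ge\operatorname{dist}(\ell,\supp\rho)^2\|v\|^2.
\]
\end{lemma}
\begin{proof}
By density and Lemma~\ref{lem:weak}, we may assume that $v$ is smooth and $\rho=\pi_{\ell'}$. Then $v$ is a smooth function on $G$ with $v(g\exp Y)=e^{-i\ell'(Y)}v(g)$ for $Y\in\mathfrak h$. Where $v(g)\ne0$, put
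\[
\ell_g(Y)=\operatorname{Im}\frac{(d\rho(Y)v)(g)}{v(g)}.
\]
We have $\ell_g\circ\operatorname{Ad}g\in\ell'+\mathfrak h^\perp$, so $\ell_g$ lies in the orbit of $\ell'$. Moreover
\[
\sum_a|(d\rho(Y_a)-i\ell(Y_a))v(g)|^2\ge\|\ell_g-\ell\|^2|v(g)|^2.
\]
Now integrate over $G/H$.
\end{proof}

\begin{lemma}[Separation]\label{lem:sep}
Let $\g$ be any nilpotent Lie algebra, $F\subset\g^*$ a closed coadjoint invariant set, $\ell\notin F$ and $\kappa>0$. There are a Euclidean norm on $\g$, a smooth unit vector $v$ of $\pi_\ell$ and $\theta<1$ such that, for all $Y,Y'\in\g$:
\begin{enumerate}
\item $\|[Y,Y']\|\le\theta\|Y\|\|Y'\|$;
\item $\|(d\pi_\ell(Y)-i\ell(Y))v\|\le\theta\|Y\|$;
\item $\|\ell'-\ell\|>\kappa$ for every $\ell'\in F$.
\end{enumerate}
These conditions imply $|\ell([Y,Y'])|\le3\|Y\|\|Y'\|$.
\end{lemma}
\begin{proof}
For the last claim, put $\dot Y=d\pi_\ell(Y)-i\ell(Y)$ and $Z=[Y,Y']$. Then pair the identity $[\dot Y,\dot Y']v=\dot Zv+i\ell(Z)v$ with $v$.

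We construct the norm by induction on $\dim\g$. If $\dim\g\le1$, any sufficiently small norm works. Otherwise there are two cases.

\emph{Case 1: $\ell(Z)=0$ for some central $Z\ne0$.} Apply the induction hypothesis to $\g/\R Z$ and $F\cap Z^\perp$, and keep the vector $v$ it provides. Choose $\beta\in\g^*$ with $\beta(Z)=1$, and put
\[
\|Y\|_\eps^2=\|\bar Y\|^2+\eps^2\beta(Y)^2,
\]
where $\bar Y$ is the class of $Y$. Property (b) is clear. Since brackets depend only on classes, (a) holds with $\theta+O(\eps)$. Suppose that (c) fails for a sequence $\eps\to0$. The offending points of $F$ are bounded, and a limit point $\ell'\in F$ satisfies $|(\ell'-\ell)(Y)|\le\kappa\|\bar Y\|$ for all $Y$. Then $\ell'\in Z^\perp$, which contradicts (c) in the quotient.

\emph{Case 2: the centre is $\R Z$ and $\ell(Z)\ne0$.} Kirillov's lemma \cite{CG} gives $X_0,Y_0$ with $[X_0,Y_0]=Z$ and $\g=\R X_0\oplus\g_1$, where the ideal $\g_1$ is the centraliser of $Y_0$. Moreover $\pi_\ell$ is induced from $\pi_1=\pi_{\ell|\g_1}$.

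Let $F_1$ be the closure of the set of restrictions of elements of $F$ to $\g_1$. The coadjoint action of $\exp(sY_0)$ fixes $\ell'|\g_1$ and shifts $\ell'(X_0)$ by $\pm s\ell'(Z)$. So if $\ell_n\in F$ and $\ell_n|\g_1\to\ell|\g_1$, we can arrange that $\ell_n(X_0)=\ell(X_0)$ for large $n$. This would give $\ell\in F$. Hence $\ell|\g_1\notin F_1$, and the induction hypothesis provides a norm on $\g_1$ and a vector $v_1$.

Realise $\pi_\ell$ on functions of $x\in\R$ with values in the space of $\pi_1$. Then $X_0$ acts by $-\partial_x$, and $Y\in\g_1$ acts by $d\pi_1(e^{-x\ad X_0}Y)$. Take $v=\psi(x)v_1$, where $\psi\in C_c^\infty(-\delta,\delta)$ has $L^2$ norm $1$, and put
\[
\|Y+sX_0\|^2=\|Y\|^2+r^2s^2.
\]
Property (a) holds with $\theta+O(1/r)$, and (b) with $\theta+O(\delta)+O_\delta(1/r)$. Choose $\delta$ small and then $r$ large. Property (c) holds because restriction to $\g_1$ does not increase the dual norm.
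\end{proof}

\subsection{Uniform estimates}\label{sec:unif}
We return to our graded algebra $\g$. A \emph{cone} is a closed subset of $\g^*$ which is invariant under dilations and under the coadjoint action.

\begin{lemma}\label{lem:semi}
Let $F_n$ be a decreasing sequence of closed coadjoint invariant sets, with intersection $F$. Let $T$ be an expression with $\|T(\rho)v\|\ge c\|v\|$ on $\cH'$ for all $\rho$ supported in $F$, where $c>0$. For each $h$ there is $n$ such that $T(\rho)^*T(\rho)\ge c^2/2$ on the range of $\Pi_{0,h}$, for all $\rho$ supported in $F_n$.
\end{lemma}
\begin{proof}
Otherwise there are $\rho_n$ supported in $F_n$ and unit vectors $v_n$ in the range of $\Pi_{0,h}$ which violate the conclusion. The limit $\rho$ is supported in $F$. The class $v=[v_n]$ is a unit vector of $\cH_\omega'$ with $\|T(\rho)v\|^2\le c^2/2$, a contradiction.
\end{proof}

\begin{thm}\label{thm:unif}
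Let $F$ be a cone, and let $P$ be a matrix of homogeneous elements of degree $k$ of the complex enveloping algebra. Suppose that $d\pi_\ell(P)$ is injective on smooth vectors for all $\ell\in F\setminus\{0\}$. Put $T_s=\Lambda^sP\Lambda^{-s-k}$.
\begin{enumerate}
\item For each $s$, there is $c>0$ such that $\|T_s(\rho)v\|\ge c\|v\|$ on $\cH'$ for all $\rho$ supported in $F$.
\item If cones $F_n$ decrease to $F$, the same estimate holds with $c/2$ on $F_n$, for large $n$.
\end{enumerate}
\end{thm}
\begin{proof}
Part (b) follows from (a), Lemma~\ref{lem:semi}, \eqref{eq:dil} and Lemma~\ref{lem:IMS}, on taking $h$ with $C/h\le c^2/4$.

For (a), let $F^j=\{\ell\in F:\ell(e_1)=\dots=\ell(e_j)=0\}$. Since the weights decrease, $[\g,e_j]$ lies in the span of $e_1,\dots,e_{j-1}$. So each $F^j$ is a cone, and $d\pi_\ell(e_j)=i\ell(e_j)$ for $\ell\in F^{j-1}$.

The assertion is empty for $F^D$. Assume it for $F^j$ and all $s$. By \eqref{eq:dil} and Lemma~\ref{lem:weak}, to get it for $F^{j-1}$ it suffices to treat representations supported in
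\[
S=\{\ell\in F^{j-1}:|\ell(e_j)|=1\}.
\]
Such representations satisfy $\Lambda\ge1$, by Lemma~\ref{lem:weak}.

Apply Lemma~\ref{lem:semi} to the sets $\{\ell\in F^{j-1}:|\ell(e_j)|\le1/n\}$. If $\rho$ is supported in $S$, then $\rho\circ\alpha_{2^{-i}}$ is supported in the $n$-th set once $2^i\ge n$. By \eqref{eq:dil} and Lemma~\ref{lem:IMS}, $T_s(\rho)$ is therefore bounded below on some subspace $\{\Lambda\ge\lambda\}$, uniformly in $\rho$. Consequently, for every $s$,
\begin{equation}\label{eq:modlow}
\|v\|\le C_s\big(\|T_s(\rho)v\|+\|\Lambda^{-1}v\|\big)\qquad\text{whenever }\supp\rho\subset S.
\end{equation}

Suppose now that $T_s(\rho_n)v_n\to0$, with $\supp\rho_n\subset S$ and $\|v_n\|=1$. The limit $\rho$ is supported in $S$. By \eqref{eq:modlow}, there is $h$ such that $\|\Pi_{0,h}v_n\|$ stays away from $0$. Hence the orthogonal projection $v'$ of $[v_n]$ onto $\cH_\omega'$ is nonzero. Both $T_s$ and its adjoint preserve $\cH_\omega'$, so $T_s(\rho)v'=0$. Thus $v=\Lambda_\rho^{-s-k}v'$ is a nonzero solution of $d\rho(P)v=0$. By \eqref{eq:modlow} and Lemma~\ref{lem:reg}, $v$ is smooth.

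The components of $v$ generate a separable subrepresentation. It is a direct integral of irreducible representations $\pi_x$, almost all of which correspond to points of $S$ \cite[\S\S8.5--8.6]{Dix}. By \cite{DM}, $v$ is a finite sum of vectors $\rho(f)v''$ with $f\in C_c^\infty(G)$. So almost every component $v_x$ is smooth and satisfies $d\pi_x(P)v_x=0$. The hypothesis gives $v=0$, a contradiction.
\end{proof}

\section{Limits and the Helffer--Nourrigat cone}\label{sec:cone}
We return to setting (P). Sections~\ref{sec:upper} and~\ref{sec:lower} prove the two inclusions between the supports of limits and the cone. Section~\ref{sec:positivity} deduces a positivity criterion for expressions.

\subsection{Limits are supported in the cone}\label{sec:upper}
We use the Fefferman--Phong inequality in the following form \cite{FP}, \cite[Theorem~18.6.8]{Hor}. If $a\ge0$ ranges over a bounded subset of $S^2=S^2_{1,0}(\R^d\times\R^d)$, then $a^w\ge-C$ uniformly.

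\begin{prop}\label{prop:upper}
Let $\rho$ be a limit, and let $K\subset S^*M$ be a compact set lying over a chart. The restriction of $\rho$ to $\cH_K$ is supported in $\Gamma_K$.
\end{prop}
\begin{proof}
Let $\ell\notin\Gamma_K$. Choose a compact neighbourhood $K'$ of $K$, over the same chart, with $\ell\notin\Gamma_{K'}$. Apply Lemma~\ref{lem:sep} with $F=\Gamma_{K'}$ and $\kappa^2=D+1$. Put $q_a=p^t_{Y_a}-\ell(Y_a)$. By the definition of the cone and compactness, for small $t$ we have $\sum_aq_a^2\ge D+1$ at all covectors over $K'$.

Let $b$ be a real function, homogeneous of degree $0$, equal to $1$ on $K$ and supported in $K'$. Let $\psi$ be a real smooth function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
\[
b_t=b\,\psi(t^{1/2}|\xi|),\qquad r_a=q_ab_t.
\]
We identify $L^2$ spaces in the chart using the square root of the density. We regard $b_t^w$ and $r_a^w$ as operators on $M$ by cutting off their kernels, at a cost $O(t^\infty)$.

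The family $b_t$ is bounded in $S^0$ and supported in $|\xi|\ge t^{-1/2}$. So $t^{-1/2}b_t$ and $t^{-1/2}r_a$ are bounded in $S^1$. For real $r\in S^1$, the operator $(r^w)^2-(r^2)^w$ has order $0$. The symbol $t^{-1}(\sum_ar_a^2-(D+1)b_t^2)$ is nonnegative and bounded in $S^2$. The Fefferman--Phong inequality therefore gives
\[
\sum_a\|r_a^wu\|^2\ge(D+1)\|b_t^wu\|^2-Ct\|u\|^2.
\]
In operator norm we have
\[
ir_a^w=b_t^w\big(X^t_{Y_a}-i\ell(Y_a)\big)+O(t),\qquad (b_1^w-b_t^w)E_a^t=O(t^{1/2}).
\]
By Proposition~\ref{prop:limit}(c) and (d), the sequence $b_{t_n}^w$ acts as the identity on $\cH_K$. Passing to the limit, we obtain
\begin{equation}\label{eq:FPlim}
\sum_a\|(d\rho(Y_a)-i\ell(Y_a))v\|^2\ge(D+1)\|v\|^2
\end{equation}
for $v\in\cH_K\cap\cD_\omega$. Spectral cutoffs in $\Lambda_\rho$ extend this to all smooth vectors of $\cH_K$.

If $\ell$ were in the support, \eqref{eq:FPlim} would hold in $\pi_\ell$ by Lemma~\ref{lem:weak}. But for the vector of Lemma~\ref{lem:sep}, the left side is at most $D$.
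\end{proof}

\subsection{Every point of the cone occurs}\label{sec:lower}
The next statement is proved in Appendix~\ref{app}. What matters is that $C_0$ does not depend on the norm.

\begin{prop}\label{prop:packets}
There is a constant $C_0$, depending only on $d=\dim M$ and $D$, with the following property. Let $t_n\to0^+$, $[x_n,\xi_n]\to z$ and $J_{t_n}(x_n,\xi_n)\to\ell\ne0$. Give $\g$ a Euclidean norm such that $\|[Y,Y']\|\le\|Y\|\|Y'\|$ and $|\ell([Y,Y'])|\le3\|Y\|\|Y'\|$. Then there are unit vectors $u_n\in C^\infty(M)$ with
\[
\limsup_n\|(X^{t_n}_{Y_a}-i\ell(Y_a))u_n\|\le C_0,\qquad\|(A-\sigma_0(A)(z))u_n\|\to0
\]
for all $a$ and all $A\in\Psi^0$.
\end{prop}

\begin{prop}\label{prop:lower}
If $\ell\in\Gamma_z\setminus\{0\}$, there is a limit $\rho$ whose restriction to $\cH_{\{z\}}$ has $\ell$ in its support.
\end{prop}
\begin{proof}
Choose $t_n,x_n,\xi_n$ as in the definition of $\Gamma_z$, and let $\rho$ be the limit for $(t_n)$. Let $\mathcal V\subset\cH_\omega$ be the subspace on which each $A\in\Psi^0$ acts by $\sigma_0(A)(z)$. It is the sum of $\cH_{\{z\}}$ and a space of invariant vectors. So it suffices to show that $\ell$ lies in the support $F$ of $\rho|_{\mathcal V}$.

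Suppose not. Apply Lemma~\ref{lem:sep} with $\kappa=\sqrt DC_0+1$, and then Proposition~\ref{prop:packets} with the resulting norm. The numbers $\langle\Delta_{t_n}u_n,u_n\rangle$ are bounded. Hence $v=[u_n]$ is the limit, as $r\to\infty$, of the vectors $[1_{[0,r]}(\Delta_{t_n})u_n]$, which lie in $\cD_\omega$ by Lemma~\ref{lem:energy}. So $v$ is a unit vector of $\mathcal V$. For $v'\in\cD_\omega$,
\[
|\langle v,(d\rho(Y_a)-i\ell(Y_a))v'\rangle|\le C_0\|v'\|.
\]
Since $\cD_\omega$ is a core for the generators, $v$ is a $C^1$ vector and $\|(d\rho(Y_a)-i\ell(Y_a))v\|\le C_0$. Lemma~\ref{lem:dist} gives $\operatorname{dist}(\ell,F)\le\sqrt DC_0<\kappa$, a contradiction.
\end{proof}

\subsection{Positivity at high frequency}\label{sec:positivity}
\begin{thm}\label{thm:pos}
Let $T$ be a square expression and $\mu\in\R$. The following are equivalent.
\begin{enumerate}
\item $T(z,\pi_\ell)\ge\mu$ for all $z\in S^*M$ and $\ell\in\Gamma_z\setminus\{0\}$.
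\item For every $\eps>0$ there is $\lambda$ such that $T\ge\mu-\eps$ on the spectral subspace $\{\Lambda\ge\lambda\}$.
\end{enumerate}
\end{thm}
\begin{proof}
Assume (b). Then $T_\omega\ge\mu$ in every limit. On $\cH_{\{z\}}$ we have $T_\omega=T(z,\rho)$. So (a) follows from Proposition~\ref{prop:lower} and Lemma~\ref{lem:weak}.

Assume (a). We first show that $T_\omega\ge\mu$ in every limit. Let $\eps>0$, and partition $S^*M$ into finitely many Borel sets $\Omega$ of small diameter. Fix $z\in\Omega$, and let $K=\overline\Omega$. By continuity in $z$, we have $T(z,\pi_\ell)\ge\mu-\eps$ for all $\ell\in\Gamma_K\setminus\{0\}$. By Proposition~\ref{prop:upper} and Lemma~\ref{lem:weak}, $T(z,\rho)\ge\mu-\eps$ on $\cH_\Omega$. On this space $\|T_\omega-T(z,\rho)\|\le\eps$, if the diameter is small enough. Summing over $\Omega$ gives $T_\omega\ge\mu-2\eps$, and the claim follows.

Now fix $h$ and $\eps$. Suppose there were $j_n\to\infty$ and unit vectors $u_n$ in the range of $\Pi_{j_n,h}$ with $\Re\langle Tu_n,u_n\rangle<\mu-\eps$. The sequence $(u_n)$ would be band-limited for $t_n=2^{-j_n}$, contradicting the claim. So $T\ge\mu-\eps$ on the range of $\Pi_{j,h}$ for all large $j$. Lemma~\ref{lem:IMS}, with $h$ large, gives (b).
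\end{proof}

Applying the theorem to $-T^*T$, where $T=P\Lambda^{-k}$ and $P$ is a presentation of the zero operator, gives the following.
\begin{cor}
For $\ell\in\Gamma_z\setminus\{0\}$, the symbol $\sigma(P,z,\pi_\ell)$ does not depend on the presentation of $P$ as an operator of order $k$.
\end{cor}

\section{Maximal hypoellipticity}\label{sec:proofs}
We prove Theorems~\ref{thm:B}, \ref{thm:C} and~\ref{thm:A} in this order, and then turn to the examples.

If $\ell\ne0$ and $e_j$ is the first basis vector with $\ell(e_j)\ne0$, then $d\pi_\ell(e_j)=i\ell(e_j)$. So $\Lambda_{\pi_\ell}$ is bounded below, and all its real powers are bijections of $C^\infty(\pi_\ell)$. We use this without comment.

\subsection{Proof of Theorem~\ref{thm:B}}
Put $T_s=\Lambda^sP\Lambda^{-s-k}$. For a scalar $B\in\Psi^0$, put $B_s=\Lambda^{s+k}B\Lambda^{-s-k}$, an expression with symbol $\sigma_0(B)$.

\emph{\textup{(b)} for one $s$ implies \textup{(a)}.} The estimate says that $\|B_sv\|\le C(\|T_sv\|+\|\Lambda^{-1}v\|)$. Theorem~\ref{thm:pos}, applied to $2C^2T_s^*T_s-B_s^*B_s$ with $\mu=0$, gives
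\[
|\sigma_0(B)(z_0)|\,\|v\|\le\sqrt2\,C\,\|T_s(z_0,\pi_\ell)v\|.
\]
This implies (a).

\emph{\textup{(a)} implies \textup{(c)}.} Apply Theorem~\ref{thm:unif} to the principal part of $P$ at $z_0$, with $F=\Gamma_{z_0}$ and $F_n=\Gamma_{K_n}$, where $K_n$ are compact neighbourhoods shrinking to $z_0$. Using continuity in $z$, we find for each $s$ a neighbourhood of $z_0$ on which $T_s(z,\pi_\ell)$ is uniformly bounded below for $\ell\in\Gamma_z\setminus\{0\}$. Taking $s=0$ shows that the set $U$ of points satisfying (a) is open. By compactness, for every $s$ the lower bound is uniform on compact subsets of $U$.

Let $z\in U$, and let $K\subset U$ be a compact neighbourhood of $z$. Choose a scalar $B'\in\Psi^0$ which is smoothing near $z$ and elliptic on the closure of $S^*M\setminus K$. For every $s$, the expression $T_s^*T_s+(B'_s)^*B'_s$ satisfies Theorem~\ref{thm:pos}(a) with some $\mu>0$. Splitting $u$ into high and low frequencies, we get
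\[
\|u\|_{s+k}\le C_s\big(\|Pu\|_s+\|B'u\|_{s+k}+\|u\|_{s+k-1}\big).
\]
Lemma~\ref{lem:reg} therefore applies to the column $(P,\Lambda^kB')$.

Suppose that $Pu\in W^s$ and $u\in W^{s+k-1}$ at $z$. Let $B$ be elliptic at $z$, with small enough microsupport. Then $PBu=BPu+[P,B]u\in W^s$, and $B'Bu$ is smooth. So $Bu\in W^{s+k}$. Starting from $u\in W^{-\infty}$, finitely many such steps prove (c).

\emph{\textup{(c)} implies \textup{(b)} for every $s$.} Let $B$ be elliptic at $z_0$, with microsupport in the neighbourhood given by (c). By a partition of unity, $B$ maps $\{u\in W^{s'}:Pu\in W^s\}$ into $W^{s+k}$, for any $s'$. The closed graph theorem gives
\begin{equation}\label{eq:cg}
\|Bu\|_{s+k}\le C(\|Pu\|_s+\|u\|_{s'}).
\end{equation}

\emph{The global statements.} If $U=S^*M$, a partition of unity gives global regularity for every $s$. Global regularity for one $s$ gives \eqref{eq:cg} with $B=1$, and hence $U=S^*M$.

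Under the bracket condition, the $E_a^1$ form an elliptic system, so $W^{Nl}\subset H^l$ for all $l\ge0$. Hence $W^\infty=C^\infty(M)$, the space $W^{-\infty}$ contains all distributions, and $W^{s+k}\subset W^{s+k-1}$ is compact. The estimate in (b) with $B=1$ is then equivalent to $P$ having closed range and finite dimensional kernel. On Hilbert spaces, this is left invertibility modulo compact operators.\qed

\medskip
It remains to justify \eqref{eq:Wk}. If $k$ is a common multiple of the weights, the column $(X_j^{k/\nu_j})_j$ has injective symbol. Indeed, a smooth vector killed by a power of each $d\pi(\tilde X_j)$ is invariant. By Theorem~\ref{thm:B},
\begin{equation}\label{eq:norms}
W^k=\{u\in L^2:X_j^{k/\nu_j}u\in L^2\text{ for all }j\},\qquad\|u\|_k\asymp\|u\|+\sum_j\|X_j^{k/\nu_j}u\|.
\end{equation}
With Lemma~\ref{lem:decay}, this gives \eqref{eq:Wk}. In particular the scale $W^s$ does not depend on our choices.

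\subsection{Proof of Theorem~\ref{thm:C} and optimal constants}
Put $T=\Lambda^{-k/2}P\Lambda^{-k/2}$. Condition (a) of Theorem~\ref{thm:C} is condition (a) of Theorem~\ref{thm:pos} with $\mu=0$. Condition (b) of Theorem~\ref{thm:C} says that $T\ge-\eps-C_\eps\Lambda^{-k}$ as quadratic forms. Since $T$ is bounded, splitting into high and low frequencies shows that this is condition (b) of Theorem~\ref{thm:pos}.\qed

\begin{cor}\label{cor:const}
Let $P$ and $Q$ have order $k\ge1$, and suppose that $P$ satisfies Theorem~\ref{thm:B}\textup{(a)} at every point. Consider the constants $C$ for which an estimate $\|Qu\|^2\le C^2\|Pu\|^2+C'\|u\|^2$ holds on smooth functions. Their infimum is the least $C$ such that
\[
\|\sigma(Q,z,\pi_\ell)v\|\le C\|\sigma(P,z,\pi_\ell)v\|
\]
for all $z$, all $\ell\in\Gamma_z\setminus\{0\}$ and all smooth $v$.
\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:C} to $C^2P^*P-Q^*Q$. The term $\eps\|u\|_k^2$ is absorbed using $\|u\|_k\le C''(\|Pu\|+\|u\|)$.
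\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}\label{sec:local}
Identify a neighbourhood of the base point $x_0$ of $z_0$ with an open subset of a torus. Replace $X_j$ and $A_I$ by $\chi X_j\chi$ and $\chi A_I\chi$, where $\chi$ is a real cutoff equal to $1$ near $x_0$. On functions supported in a small neighbourhood $V$ of $x_0$, this changes $X^I$ and $P$ by smoothing operators.

Add a generator $X_{m+1}$ of weight $1$, with imaginary principal symbol. We choose it smoothing near $z_0$, and elliptic on the common zeros of the $p_Y$, $Y\in\f^{\le N}$. The new system satisfies the bracket condition everywhere. Its cone at $z_0$ is the pullback of the old cone by the quotient map which kills $\tilde X_{m+1}$. So condition (a) is unchanged. This construction works equally well with weights.

Assume (a). By \eqref{eq:cg}, we have $\|B_1u\|_k\le C(\|Pu\|+\|u\|)$ for some $B_1$ which is microlocally the identity near $z_0$. If $B$ has small microsupport, then $BX^I-BX^IB_1$ is smoothing. This gives (b).

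Assume (b). Let $B_1$ be elliptic at $z_0$, with kernel supported in $V\times V$, and with microsupport in the region where $B$ is elliptic and $X_{m+1}$ is smoothing. By \eqref{eq:norms}, and (b) applied to $B_1u$,
\[
\|B_1u\|_k\le C\Big(\sum_{j\le m}\|BX_j^kB_1u\|+\|u\|\Big)\le C(\|PB_1u\|+\|u\|)\le C(\|Pu\|+\|u\|_{k-1}).
\]
Theorem~\ref{thm:B} now gives (a). The same computation shows that (a) still follows if the remainder $\|u\|$ in (b) is replaced by $\sum_{|I|<k}\|X^Iu\|$.\qed

\subsection{Examples}\label{sec:examples}
\begin{ex}
Consider Example~\ref{ex:intro}, extended to a torus as in Section~\ref{sec:local}. We have $\{p_1,p_2\}=2x_1\xi_3$ and $\{p_1,\{p_1,p_2\}\}=2\xi_3$, so $N=4$ and $\g$ is the Engel algebra. In coordinates indexed by weight,
\[
J_t=(t\xi_1,\ t^2p_2,\ 2t^3x_1\xi_3,\ 2t^4\xi_3),\qquad\Gamma_{z_0}=\{\ell:\ell_2\ge0,\ \ell_4\ge0,\ 2\ell_2\ell_4\ge\ell_3^2\}.
\]
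The points with $\ell_4=0$ are characters. There the symbol is $(\ell_1^2+\ell_2)^2$, which vanishes only at $0$. Up to dilation, the other representations act on $L^2(\R)$ by $\tilde X_1\mapsto\partial_x$ and $\tilde X_2\mapsto i(x^2+b)$, with $b\ge0$. There the symbol is $(-\partial_x^2+x^2+b)^2-2\lambda$. It is injective on Schwartz functions for all $b\ge0$ exactly when $2\lambda\notin[1,\infty)$.
\end{ex}

Finally, we show that the finite type hypothesis cannot be omitted. The element $\tilde X_1^2+\tilde X_2^2$ is injective on the smooth vectors of every nontrivial irreducible representation of every connected Lie group whose Lie algebra is generated by $\tilde X_1,\tilde X_2$. So it satisfies the criterion for any choice of cone.

\begin{prop}\label{prop:counter}
There is a smooth real function $f$ on the circle such that, for $X_1=\partial_x$ and $X_2=f(x)\partial_y$ on the torus, the estimate $\|X_2^2u\|\le C(\|(X_1^2+X_2^2)u\|+\|u\|)$ fails.
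\end{prop}
\begin{proof}
Let $r_n=4^{-n}$ for $n\ge1$. The intervals $I_n=[r_n,3r_n]$ are disjoint. With a real $0\ne\chi\in C_c^\infty(-1,1)$, put
\[
f(x)=\sum_ne^{-1/r_n}\chi\big((x-2r_n)/r_n^2\big).
\]
For large $n$, choose an integer $\eta$ such that $V=\eta^2f^2$ satisfies $1\le r_n\int_{I_n}V\le4$. Let $v$ solve $v''=Vv$ with $v(2r_n)=1$ and $v'(2r_n)=0$. Gronwall's lemma gives $1\le v\le C$ and $|v'|\le C/r_n$ on $I_n$.

Put $u=e^{i\eta y}v(x)\psi((x-2r_n)/r_n)$, where $\psi\in C_c^\infty(-1,1)$ equals $1$ on $[-\frac12,\frac12]$. Then
\[
\|(X_1^2+X_2^2)u\|^2+\|u\|^2\le Cr_n^{-3}.
\]
Within $I_n$, the function $V$ is supported in an interval of length $2r_n^2$. By the Cauchy--Schwarz inequality, $\|X_2^2u\|^2\ge c\int_{I_n}V^2\ge c'r_n^{-4}$.
\end{proof}

\appendix
\section{Proof of Proposition~\ref{prop:packets}}\label{app}
We write $t=t_n$ and $\lambda=|\xi_n|$, in a chart near $z$. Since $\ell\ne0$, we have $\lambda\to\infty$. Throughout, $n$ is large. The constants $C,c,\delta$ depend only on $d$ and $D$. The constants implicit in $O(\cdot)$ may also depend on the system, on $\ell$ and on the norm.

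\subsection{The Hamiltonian flows}
Use the symplectic coordinates
\[
\zeta=\big(\lambda^{1/2}(x-x_n),\ \lambda^{-1/2}(\xi-\xi_n)\big)\in\R^{2d}.
\]
Put $q_a=p^t_{Y_a}-\ell(Y_a)$ and $H_a=H_{q_a}$. On a ball whose radius is a small fixed multiple of $\lambda^{1/2}$,
\begin{equation}\label{eq:der}
\partial_\zeta^\gamma q_a=O(t\lambda^{1-|\gamma|/2}),\qquad|\gamma|\ge1.
\end{equation}
By \eqref{eq:poisson},
\[
\{q_a,q_b\}=\sum_ec_{ab}^eq_e+c_{ab}^0.
\]
Each coefficient is a constant of modulus at most $3$, plus $t$ times a smooth function on $[0,1]\times S^*M$. In particular its gradient in $\zeta$ is $O(t\lambda^{-1/2})$.

For $y\in\R^D$ with $|y|\le1$, let $\phi_y^s$ be the flow of $H_y=\sum y_aH_a$, and put $\zeta(y)=\phi_y^1(0)$. By \eqref{eq:der}, the field $H_y$ has size $O(t\lambda^{1/2})$ and Lipschitz constant $O(t)$. So all trajectories considered below stay in the ball. Since $q_a(0)\to0$, Gronwall's lemma gives $|q_a(\zeta(y))|\le C$. At the points $\zeta(y)$ we therefore have
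\begin{equation}\label{eq:brH}
|\{q_a,q_b\}|\le C,\qquad[H_a,H_b]=\sum_ec_{ab}^eH_e+O(t\lambda^{-1/2}).
\end{equation}

We now lift the $H_a$ to the parameter space, following the idea of \cite{RS}. Put $h_a(s)=d\phi_y^{1-s}(H_a(\zeta(sy)))$. Then $\partial_a\zeta(y)=\int_0^1h_a(s)\,ds$ and $h_a(1)=H_a(\zeta(y))$. By \eqref{eq:brH},
\[
h_a'(s)=\sum_{b,e}y_b\,c_{ba}^e(\zeta(sy))\,h_e(s)+O(t\lambda^{-1/2}).
\]
Solving this linear system gives
\begin{equation}\label{eq:lift}
\partial_a\zeta(y)=\sum_bM_{ab}(y)H_b(\zeta(y))+O(t\lambda^{-1/2}),
\end{equation}
where $M(0)$ is the identity. The matrix $M$ is bounded by $C$ in $C^2$. Indeed, the flows project to flows on $S^*M$ which depend smoothly on $(t,y)$, so the $y$-derivatives of $c^e_{ab}(\zeta(sy))$ are $O(t)$.

On a ball $|y|\le c$, define $V_a=\sum_b(M^{-1})_{ab}\partial_b$, and put $V_Z=\sum Z_aV_a$ for $Z\in\R^D$. Then
\begin{equation}\label{eq:V}
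d\zeta(V_a)=H_a(\zeta)+O(t).
\end{equation}
Let $B_r$ be the ball of radius $r$ about $0$ in $\R^D$. By the inverse function theorem, for small $\delta$, any two points of $B_{2\delta}$ are joined by a time one trajectory of some $V_Z$ with $|Z|\le C\delta$.

\subsection{A doubling property}
Write $\zeta=\zeta(y)$, $\zeta'=\zeta(y')$ and $\langle\zeta\rangle=(1+|\zeta|^2)^{1/2}$. For $S\subset B_c$, put
\[
\cE(S)=\iint_{S\times S}\langle\zeta-\zeta'\rangle^{-2d-1}\,dy\,dy'.
\]
By Schur's test, $\cE(S)$ is comparable to $\sum_Q|S\cap\zeta^{-1}(Q)|^2$, where $Q$ runs over the unit lattice cubes of $\R^{2d}$. The same is true with the kernel $e^{-|\zeta-\zeta'|^2/4}$. In particular $\cE^{1/2}$ is subadditive up to a constant. We claim that
\begin{equation}\label{eq:doubling}
\cE(B_{2\delta})\le C\,\cE(B_\delta).
\end{equation}

Let $y_0\in B_{2\delta}$, and let $\Phi$ be the time one flow of a field $V_Z$, $|Z|\le C\delta$, which sends $y_0$ to $0$. For small $\delta$, the map $\Phi$ is $2$-bi-Lipschitz on $y_0+B_{\delta/2}$, so it sends this ball into $B_\delta$. By \eqref{eq:V}, $\zeta(\Phi y)=\phi_Z^1(\zeta(y))+O(t)$. Hence
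\[
\langle\zeta(\Phi y)-\zeta(\Phi y')\rangle\le C\langle\zeta-\zeta'\rangle,
\]
which gives $\cE(y_0+B_{\delta/2})\le C\cE(B_\delta)$. Covering $B_{2\delta}$ by $C$ such balls proves \eqref{eq:doubling}.

Note also that $\cE(B_\delta)\ge c\lambda^{-d-1}$. Errors of size $O(\lambda^{-\infty})$ are therefore negligible below.

\subsection{The test functions}
A translation, a modulation and a dilation implement the change to the coordinates $\zeta$ unitarily. In the new variable, still called $x$, let $\hat Z=(x,-i\partial_x)$. For $\zeta=(\zeta_1,\zeta_2)$, put
\[
g_\zeta(x)=\pi^{-d/4}e^{i\zeta_2\cdot(x-\zeta_1/2)-|x-\zeta_1|^2/2},\qquad\zeta\wedge\zeta'=\zeta_2\cdot\zeta_1'-\zeta_1\cdot\zeta_2'.
\]
We regard the $g_{\zeta(y)}$ as functions on $M$ by a fixed cutoff in the chart, at a cost $O(\lambda^{-\infty})$. Direct computation gives
\begin{gather}
\langle g_\zeta,g_{\zeta'}\rangle=e^{-|\zeta-\zeta'|^2/4+i\zeta\wedge\zeta'/2},\label{eq:gram}\\
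\frac d{ds}g_\zeta=i\Big(\dot\zeta\wedge(\hat Z-\zeta)+\tfrac12\dot\zeta\wedge\zeta\Big)g_\zeta,\qquad H_q\wedge(\hat Z-\zeta)=-dq(\zeta)(\hat Z-\zeta).\label{eq:dg}
\end{gather}

A \emph{molecule} at $\zeta$ is a phase space translate by $\zeta$ of a function in a bounded subset of the Schwartz space, this subset being independent of $n$ and $y$. Molecules at $\zeta$ and $\zeta'$ have inner product $O(\langle\zeta-\zeta'\rangle^{-2d-1})$. Taylor's formula for the Weyl symbols, with \eqref{eq:der}, gives modulo $O(\lambda^{-\infty})$
\begin{align}
(X^t_{Y_a}-i\ell(Y_a))g_\zeta&=i\big(q_a(\zeta)+dq_a(\zeta)(\hat Z-\zeta)\big)g_\zeta+t\cdot\text{molecule},\label{eq:Xg}\\
(A-\sigma_0(A)(z))g_\zeta&=o(1)\cdot\text{molecule},\qquad A\in\Psi^0.\label{eq:Ag}
\end{align}

Consider the one-form $\beta=\frac12\sum_a(\partial_a\zeta\wedge\zeta)\,dy_a$. The coefficients of $d\beta$ are $\pm\partial_a\zeta\wedge\partial_b\zeta$. Since $H_a\wedge H_b=\{q_a,q_b\}$, they are bounded by $C$, by \eqref{eq:der}, \eqref{eq:brH} and \eqref{eq:lift}. The Poincar\'e lemma gives a real function $\tau(y)$ with $|d\tau+\beta|\le C$ on $B_c$.

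Put $G_y=e^{i\tau(y)}g_{\zeta(y)}$. Combining \eqref{eq:V}, \eqref{eq:dg} and \eqref{eq:Xg}, the terms linear in $\hat Z-\zeta$ cancel, and we get
\[
(X^t_{Y_a}-i\ell(Y_a))G_y=-V_aG_y+i\kappa_a(y)G_y+t\cdot\text{molecule},
\]
where $\kappa_a=q_a(\zeta)+(d\tau+\beta)(V_a)$ is bounded by $C$.

Fix $f\in C_c^\infty(B_{2\delta})$ with $0\le f\le1$ and $f=1$ on $B_\delta$, and define
\[
u=\int f(y)\,G_y\,dy.
\]
Integrating $V_a$ by parts, and using \eqref{eq:gram} and \eqref{eq:Ag}, we obtain
\begin{equation}\label{eq:up}
\|(X^t_{Y_a}-i\ell(Y_a))u\|^2\le(C+O(t))\,\cE(B_{2\delta}),\qquad\|(A-\sigma_0(A)(z))u\|^2=o(1)\,\cE(B_{2\delta}).
\end{equation}

It remains to bound $\|u\|$ from below. By \eqref{eq:gram},
\[
\|u\|^2=\iint f(y)f(y')e^{-|\zeta-\zeta'|^2/4}\cos\vartheta\,dy\,dy',\qquad\vartheta=\tau(y)-\tau(y')+\tfrac12\zeta\wedge\zeta'.
\]
Join $y'$ to $y$ by a trajectory $\gamma$ of $V_Z$ with $|Z|\le C\delta$, and write $\zeta_s=\zeta(\gamma(s))$. The definition of $\beta$ gives
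\[
\vartheta=\int_\gamma(d\tau+\beta)-\frac12\int_0^1\dot\zeta_s\wedge(\zeta_s-\zeta')\,ds.
\]
The first term is at most $C\delta$ in modulus. For the second, put $h=H_Z(\zeta')$. By \eqref{eq:V} and the Lipschitz bound on $H_Z$,
\[
\dot\zeta_s=h+O(t\langle h\rangle),\qquad\zeta_s-\zeta'=sh+O(t\langle h\rangle).
\]
So $\langle h\rangle\le2\langle\zeta-\zeta'\rangle$, and the second term is $O(t)\langle\zeta-\zeta'\rangle^2$. With $C\delta\le1$, it follows that $\cos\vartheta\ge\frac12-O(t)\langle\zeta-\zeta'\rangle^2$. Using \eqref{eq:doubling}, we conclude that
\[
\|u\|^2\ge c\,\cE(B_\delta)-O(t)\,\cE(B_{2\delta})\ge c'\,\cE(B_{2\delta}),
\]
where $c'>0$ depends only on $d$ and $D$. Together with \eqref{eq:up}, this shows that $u_n=u/\|u\|$ has the required properties.\qed

\end{document}
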